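\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The Kirchhoff--Pokhozhaev wave equation and Jacobi ellipsoidal coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We integrate the quasilinear wave equation $u_{tt}=(1+\|\nabla u\|^2)^{-2}\Delta u$ by Jacobi's method, in every dimension and for discrete as well as continuous spectrum. The flow is globally well posed in the energy space, half a derivative below the known local theory of Kirchhoff equations. Below the critical energy we determine the long time behavior of large solutions. In a bounded domain, sufficiently regular solutions are almost periodic unless they satisfy an explicit degeneracy condition. In $\R^d$, every solution with compactly supported data approaches a free wave in a rescaled time, and the energy spectrum of this wave is given by a closed formula.
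\end{abstract}
\maketitle

\section{Introduction.}

\subsection{\bf Arnold's problem.}
Problem 1981--29 of Arnold \cite{A} asks for an infinite dimensional version of Jacobi's ellipsoidal coordinates, and for equations of mathematical physics which can be solved with it. Kostyuchenko and Stepanov \cite{KS} described the range of such coordinates for a discrete spectrum. Vaninsky \cite{V} recognized them in the spectra of a Krein string and used them to linearize the Camassa--Holm flow. In that example the coordinates form a sequence, there is one space variable, and the equation was already accessible through its Lax pair.

We give an answer in which the dimension and the type of the spectrum are arbitrary. The equation is a quasilinear model of a vibrating body, and the method settles its basic analytic questions for large data. A string appears again, but now it lies along the time axis.

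\subsection{\bf The Kirchhoff--Pokhozhaev equation.}
In equations of Kirchhoff type the wave speed depends on the total stretching $\int|\nabla u|^2$. They are locally well posed in $H^{3/2}\times H^{1/2}$, \cite{AP}. Pokhozhaev \cite{P} found that one of them,
\begin{equation}\label{kp}
u_{tt}=\frac{\Delta u}{\bigl(1+\int|\nabla u|^2\bigr)^2},
\end{equation}
has a second integral, and obtained global solutions in $H^2\times H^1$. We know of no nonlinear Kirchhoff equation which has been shown to be well posed in the energy space $H^1\times L^2$. Scattering is known for small data; see \cite{GH,DS,Y}.

Let $H$ be a real Hilbert space and $\Lambda\ge0$ a self-adjoint operator with trivial kernel, for instance $\sqrt{-\Delta}$ in $\R^d$ or in a domain with Dirichlet conditions. In the variables $x=\Lambda u$, $p=u_t$ the equation reads
\begin{equation}\label{sys}
\dot x=\Lambda p,\qquad \dot p=-c\,\Lambda x,\qquad\quad c=q^{-2},\quad q=1+|x|^2 .
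\end{equation}
The energy is $E=|p|^2+1-1/q$. We put
$$
c_0=1-E=1/q-|p|^2 .
$$
A {\it conservative solution} is a weakly continuous curve in $H\times H$ which satisfies \eqref{sys} when tested against $\Dom\Lambda$, and along which $E$ is constant.

\begin{thm}\label{t1}
Through every point of $H\times H$ there passes exactly one conservative solution. It is global and strongly continuous, and it depends continuously on the data, uniformly on bounded time intervals. If $E<1$ and $0\le r\le1$, then $|\Lambda^rx|+|\Lambda^rp|$ is bounded on $\R$ whenever it is finite at $t=0$.
\end{thm}

The level $E=1$ is critical. Below it $q\le1/c_0$. Above it all solutions escape to infinity linearly (Remark \ref{big}). The condition $E<1$ does not make the data small: it holds for every $u(0)$ if $u_t(0)=0$.

\subsection{\bf Ellipsoidal coordinates. The spectral matrix.}
For smooth solutions, the unit vector $(1,x)/\sqrt q$, regarded as a function of
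$$
\tau=\int_0^t\frac{ds}{q(s)},
$$
solves Neumann's problem on the sphere of $\R\oplus H$ with the operator $0\oplus\Lambda^2$. This is Kn\"orrer's change of time \cite{Kn}. It loses its meaning in the energy space, where $q$ is merely continuous, but it suggests the following definition.

Let $\Pi$ be the spectral resolution of $\Lambda$. Denote by $\Sigma(B)$ the Gram matrix of the vectors $\Pi(B)x$, $\Pi(B)p$. It is a finite nonnegative matrix measure on $(0,\infty)$, with entries $\sigma_{xx},\sigma_{xp},\sigma_{pp}$. The {\it spectral matrix} is
\begin{equation}\label{W}
W(w)=\begin{pmatrix}\alpha&\beta\\ \beta&\gamma\end{pmatrix}
=\begin{pmatrix}1&0\\0&c_0\end{pmatrix}
+\int\frac{1}{w^2-k^2}\begin{pmatrix}w^2d\sigma_{xx}&wk\,d\sigma_{xp}\\ wk\,d\sigma_{xp}&w^2d\sigma_{pp}\end{pmatrix}.
\end{equation}
Its determinant $D(w)=\det W(w)$ is conserved.

If the spectrum is discrete, the zeros of $\alpha$ are Jacobi's coordinates of the point $(1,x)/\sqrt q$. At such a zero $\beta^2=-D$, which is the separation of variables. For a general spectrum the coordinates merge into the function $\chi(k)=-\pi^{-1}\arg\alpha(k+i0)\in[0,1]$, and the exponential representation of $\alpha$ gives
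$$
\alpha(w)=\exp\int_0^\infty\frac{2w^2\chi(k)\,dk}{k(w^2-k^2)},\qquad\quad \log q=2\int_0^\infty\chi(k)\frac{dk}k .
$$
In all cases the roots of the quadratic equation
\begin{equation}\label{quad}
\alpha m^2-2\beta m+\gamma=0
\end{equation}
are Weyl functions of the string with density $c(t)$. Thus the initial data determine the unknown wave speed through an inverse spectral problem.

\subsection{\bf Discrete spectrum.}
An eigenvalue $k$ of $\Lambda$ is called {\it excited} if $\Sigma(\{k\})\ne0$.

\begin{thm}\label{t2}
Let $\Lambda$ have discrete spectrum, with $O(k^d)$ eigenvalues below $k$ for some $d\ge1$. Let $E<1$ and $x(0),p(0)\in\Dom\Lambda^{(d-1)/2}$. The solution is an almost periodic function of $t$ with values in $H\times H$ if and only if every excited eigenvalue is a pole of $D$. A mode which violates this condition tends to zero as $t\to\pm\infty$.
\end{thm}

The theorem applies to every bounded domain in $\R^d$, with no condition on the spacing or the arithmetic of the eigenvalues. It covers the whole energy space below $E=1$ when $d=1$, and Pokhozhaev's class $H^2\times H^1$ when $d\le3$. The exceptional data lie on countably many analytic subsets, one for each eigenvalue.

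\subsection{\bf Continuous spectrum.}
Let $E<1$. Then $M(w)=-W(w)/w$ has positive imaginary part in the upper half--plane, and so does a branch $f$ of $\sqrt{\det M}$. In terms of the boundary values of $M$ at $t=0$ we set
\begin{equation}\label{trans}
\T(k)=\frac{(\re f)^2+\det\im M}{|f|^2}.
\end{equation}
This is the transmission probability of the string. We also set
$$
dP=\frac{dk}{\pi(1+k^2)},\qquad\quad
R(\theta)=\begin{pmatrix}\cos\theta&c_0^{-1/2}\sin\theta\\-c_0^{1/2}\sin\theta&\cos\theta\end{pmatrix}.
$$

\begin{thm}\label{t3}
Suppose that $E<1$, that $\Sigma$ is absolutely continuous, and that $\int\log\T\,dP>-\infty$. Then $c(t)\to1-E$ as $t\to\pm\infty$, and there are $(x_\pm,p_\pm)\in H\times H$ such that
$$
(x,p)(t)-R\bigl(\tau(t)\Lambda\bigr)(x_\pm,p_\pm)\longrightarrow0\qquad\text{in }H\times H .
$$
The two free waves have the same energy spectrum:
\begin{equation}\label{spec}
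c_0|\Pi(dk)x_\pm|^2+|\Pi(dk)p_\pm|^2=\frac{4\sqrt{c_0}}{\pi}\,\im f(k+i0)\,dk .
\end{equation}
For equation \eqref{kp} in $\R^d$, $d\ge1$, the hypotheses hold for all compactly supported data in $H^1\times L^2$ with $E<1$.
\end{thm}

Some condition on the data is necessary. Example \ref{osc} gives Schwartz data in $\R^d$ for which the wave speed oscillates forever.

\subsection{\bf Earlier work.}
In finite dimensions \eqref{W} is a form of the classical Lax matrix of Neumann's problem. Its relation to Schr\"odinger operators goes back to Moser \cite{M} and to Deift, Lund and Trubowitz \cite{DLT}. Higher conservation laws of \eqref{kp} were found by Boiti and Manfrin, and its normal forms and integrability on tori have been studied recently by Haus, Marrocco and their coauthors. We claim no novelty for the existence of infinitely many integrals. To our knowledge the three theorems above are new.

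Three further ideas are borrowed. Controlling high frequencies by a conserved determinant is in the spirit of \cite{KVZ}. The entropy argument of Section 5 is that of Bessonov and Denisov \cite{BD}. Writing Abel's theorem with Green functions follows Sodin and Yuditskii \cite{SY}. Their results do not apply directly, because our bands need not form a homogeneous set.

\subsection{\bf Organization of the paper.}
Section 2 introduces the string. Theorem \ref{t1} is proved in Section 3. Section 4 describes the Weyl solutions for $E<1$, and Section 5 contains the proof of Theorem \ref{t3}. The bands and gaps are estimated in Section 6. Section 7 proves Theorem \ref{t2}.

\section{The spectral problem}

Fix a conservative solution. The function $c$ is measurable, at most $1$, and locally bounded away from zero. Let $T_t(w)$ solve
\begin{equation}\label{T}
\dot T=wNT,\qquad T_0=I,\qquad\quad N=\begin{pmatrix}0&1\\-c&0\end{pmatrix}.
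\end{equation}
This is the string equation $\ddot y+w^2cy=0$ written for the vector $(y,\dot y/w)$. We have $\det T=1$. Once $c$ is known, \eqref{sys} is linear, and $(x,p)(t)=T_t(\Lambda)(x,p)(0)$ on every bounded part of the spectrum. Hence $d\Sigma_t(k)=T_t(k)\,d\Sigma_0(k)\,T_t(k)^\top$.

\begin{lem}\label{lax}
For nonreal $w$ we have $W_t(w)=T_t(w)W_0(w)T_t(w)^\top$. In particular $D$ is conserved, and $T_t(w)$ carries the lines spanned by the vectors $(1,m)$, with $m$ a root of \eqref{quad}, to the corresponding lines at time $t$.
\end{lem}

{\it Proof.} We have $\dot\sigma_{xx}=2k\sigma_{xp}$, $\dot\sigma_{xp}=k(\sigma_{pp}-c\sigma_{xx})$ and $\dot\sigma_{pp}=-2ck\sigma_{xp}$. The kernels in \eqref{W} stay bounded after multiplication by $k$, so we may differentiate under the integral. Since $c_0$ is constant, $\dot\alpha=2w\beta$ and $\dot\gamma=-2wc\beta$. Moreover,
$$
\dot\beta=w\bigl[\gamma-c\alpha+(cq-c_0-|p|^2)\bigr]=w(\gamma-c\alpha).
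$$
The last step is where the form of the nonlinearity is used. Thus $\dot W=w(NW+WN^\top)$. $\blacksquare$

The high frequencies are measured by
$$
X_\kappa=\int\frac{k^2\,d\sigma_{xx}}{\kappa^2+k^2},\qquad\quad Y_\kappa=\int\frac{k^2\,d\sigma_{pp}}{\kappa^2+k^2}.
$$

\begin{lem}\label{tails}
For $\kappa>0$,
\begin{equation}\label{tail}
X_\kappa/q+Y_\kappa\le1-D(i\kappa)\le X_\kappa/q+qY_\kappa .
\end{equation}
If $D(i\kappa)>0$, then $q(t)\le\bigl[1+(|x(0)|+\kappa\sqrt E\,|t|)^2\bigr]/D(i\kappa)$.
\end{lem}

{\it Proof.} At $w=i\kappa$ we have $\alpha=q-X_\kappa$, $\gamma=1/q-Y_\kappa$ and $\beta=-iB$, where $B=\int\kappa k\,d\sigma_{xp}/(\kappa^2+k^2)$. Therefore
$$
1-D=X_\kappa/q+\alpha Y_\kappa-B^2 .
$$
By Cauchy's inequality $B^2\le(\alpha-1)Y_\kappa$, and \eqref{tail} follows. The lower bound in \eqref{tail} gives $qD\le\alpha$. Finally $\sqrt{\alpha-1}=|\kappa(\kappa^2+\Lambda^2)^{-1/2}x|$ has Lipschitz constant at most $\kappa\sup|p|\le\kappa\sqrt E$. $\blacksquare$

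A {\it Herglotz function} is a holomorphic map of the upper half--plane $\C_+$ into itself. Put $z=w^2$ and $h=wm$.

\begin{lem}\label{root}
For $z\in\C_+$, equation \eqref{quad} has one root $h$ in each open half--plane. The upper root $h_t(z)$ is a Herglotz function, and it equals $\dot y/y$ for a solution of $\ddot y+zcy=0$.
\end{lem}

{\it Proof.} The equation takes the form
$$
-\frac{h^2}{z}-\frac1q+\int\frac{h^2d\sigma_{xx}-2hk\,d\sigma_{xp}+k^2d\sigma_{pp}}{k^2-z}=0 .
$$
The coefficient of $h^2$ has positive imaginary part, so it is not zero. For real $h$ the imaginary part of the left side vanishes only if $h=0$ and $p=0$, and then the left side equals $-1/q$. So there are no real roots. Contracting $(x,p)$ to zero moves the roots continuously to $\pm i\sqrt z$, which proves the first statement. By Lemma \ref{lax} the roots are transported by the string equation, and they cannot change half--planes. $\blacksquare$

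\section{The flow in the energy space}

We use de Branges' theorem \cite{R}. Every Herglotz function is the Weyl function of a $2\times2$ canonical system whose Hamiltonian has nonintegrable trace, and this system is unique up to a change of the independent variable.

{\it Proof of Theorem \ref{t1}. Uniqueness.} Consider a conservative solution on $[0,t_1]$. Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. If $\ddot y+zcy=0$, the vector $Z=(y-t\dot y,\dot y)$ solves the canonical system
$$
J\dot Z=z\,c(t)\begin{pmatrix}1&t\\t&t^2\end{pmatrix}Z .
$$
For the solution in Lemma \ref{root} we have $Z_2/Z_1=h_t/(1-th_t)$, which is a Herglotz function. Continue the system beyond $t_1$ by the one whose Weyl function is $h_{t_1}/(1-t_1h_{t_1})$. The combined system has Weyl function $h_0$, and $h_0$ depends only on the initial data.

Two solutions with the same data therefore give initial pieces of one canonical system, up to a change of variable. The range of the Hamiltonian determines $t$, so this change is the identity. Hence the two functions $c$ agree almost everywhere, and the solutions coincide. Negative times are covered by the symmetry $(x,p,t)\to(x,-p,-t)$.

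{\it Existence and continuity.} For data in the range of $\Pi((0,n])$, \eqref{sys} is an ordinary differential equation. Its solutions are global, since $|\dot x|\le n\sqrt E$. Such data are dense.

Now let $(x^j,p^j)$ be conservative solutions whose data converge in $H\times H$, and fix a bounded time interval. The upper bound in \eqref{tail}, applied at $t=0$, shows that $D^j(i\kappa)\to1$ as $\kappa\to\infty$, uniformly in $j$. By Lemma \ref{tails} the functions $q^j$ are uniformly bounded, and $X^j_\kappa+Y^j_\kappa\to0$ uniformly in $j$ and $t$.

Along a subsequence $c^j$ has a weak-$*$ limit $c$. The Volterra series for \eqref{T} shows that $T^j_t(k)$ converges uniformly for bounded $t$ and $k$. So the low frequencies converge strongly, while the high frequencies are uniformly small. Hence $(x^j,p^j)$ converges uniformly in $H\times H$ to a strongly continuous curve. It follows that $c=q^{-2}$ and that the limit is a conservative solution. By uniqueness the whole sequence converges.

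{\it Bounds.} If $E<1$, then $1\le q\le1/c_0$, and \eqref{tail} shows that $X_\kappa+Y_\kappa$ is comparable with its initial value, uniformly in $t$ and $\kappa$. For $0<r<1$ integrate against $\kappa^{2r-1}d\kappa$. For $r=1$ multiply by $\kappa^2$ and let $\kappa\to\infty$. $\blacksquare$

\begin{rem}
A weak solution with $x,p$ locally bounded in $\Dom\Lambda^{1/4}$ is automatically conservative. Indeed, if the index $n$ denotes projection onto $(0,n]$, then
$$
\frac{d}{dt}\bigl(|p_n|^2-1/q_n\bigr)=(q_n^{-2}-q^{-2})\,\dot q_n=o(n^{-1/2})\,O(n^{1/2})
$$
boundedly in $t$. So uniqueness is unconditional in $H^{5/4}\times H^{1/4}$. We do not know whether energy conservation is automatic in the energy space.
\end{rem}

\begin{rem}\label{big}
Let $E>1$. Since $D(i\kappa)\to c_0$ as $\kappa\to0$, we can fix $\kappa$ with $D(i\kappa)<0$. By Lemma \ref{lax}, $\rho=\sqrt{\alpha(i\kappa)}\ge1$ satisfies $\ddot\rho=\kappa^2c\rho-\kappa^2D\rho^{-3}$. So $\rho$ grows at least linearly in both time directions. With Lemma \ref{tails} this gives $q\asymp t^2$. Thus $c|x|$ is integrable, and \eqref{tail} shows that $p(t)\to p_\pm$ and $x(t)/t\to\Lambda p_\pm$ in $H$. We do not study the long time behavior at $E=1$.
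\end{rem}

\section{Weyl solutions below the critical energy}

From now on $E<1$. By \eqref{W},
$$
M(w)=-\frac{W(w)}{w}=\int_\R\frac{d\widehat\Sigma(k)}{k-w}.
$$
Here $\widehat\Sigma$ has the atom $\diag(1,c_0)$ at the origin, equals $\frac12\Sigma$ on $k>0$, and on $k<0$ is the reflection of $\frac12\Sigma$ with the sign of $\sigma_{xp}$ reversed. Its total mass is $\diag(q,1/q)$. In particular $\im M>0$ in $\C_+$.

The determinant of $M$ is the product of the Herglotz functions $M_{11}$ and $1/(M^{-1})_{22}$. So its square root $f=-\sqrt D/w$ is a Herglotz function. We have $D(i\infty)=1$ and $D(i0)=c_0$, whence
\begin{equation}\label{nu}
f(w)=\int\frac{d\nu(k)}{k-w},\qquad\quad \nu(\R)=1,\quad \nu(\{0\})=\sqrt{c_0}.
\end{equation}
The roots of \eqref{quad} are $m_\pm=(\beta\pm i\sqrt D)/\alpha$. They are never real in $\C_+$, and they tend to $\pm i/q$ at $i\infty$. Thus $m_+$ and $-m_-$ are Herglotz functions. Since $c\ge c_0^2$, the Weyl discs of \eqref{T} shrink to points, and $m_\pm(t,\cdot)$ are the Weyl functions of the half--lines $(t,\pm\infty)$. Note that
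\begin{equation}\label{Mm}
M=M_{11}\begin{pmatrix}1&\frac12(m_++m_-)\\ \frac12(m_++m_-)&m_+m_-\end{pmatrix},\qquad M_{11}(m_+-m_-)=2if .
\end{equation}

On the imaginary axis $D=\alpha\gamma+B^2$ with $\alpha\ge1$ and $\gamma\ge c_0$. Together with Lemma \ref{tails} this gives, uniformly in $t$,
\begin{equation}\label{ends}
m_+(t,i\kappa)\to i\sqrt{c_0}\quad(\kappa\to0),\qquad m_+(t,i\kappa)-\frac{i}{q(t)}\to0\quad(\kappa\to\infty).
\end{equation}

Define $y_\pm$ by $T_t(w)(1,m_\pm(0,w))=y_\pm(t,w)\,(1,m_\pm(t,w))$. Then
\begin{equation}\label{y}
y_\pm=\exp\Bigl(w\int_0^tm_\pm\,ds\Bigr)=\sqrt{\frac{\alpha_t}{\alpha_0}}\;\exp\Bigl(\pm iw\sqrt D\int_0^t\frac{ds}{\alpha_s}\Bigr).
\end{equation}
This formula takes the place of Jacobi's Abelian sums.

\begin{lem}\label{outer}
The function $e^{-i\tau w}y_+(t,w)$ is outer in $\C_+$ and positive on the imaginary axis. Almost everywhere on $\R$,
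\begin{equation}\label{flux}
\im m_+(0,k)=|y_+(t,k)|^2\,\im m_+(t,k).
\end{equation}
\end{lem}

{\it Proof.} We have $y_+=T_{11}+T_{12}m_+(0)$ and $1/y_+=T_{22}-T_{12}m_+(t)$. The entries of $T$ are entire functions of Cartwright class, and Herglotz functions are outer. So both $y_+$ and $1/y_+$ belong to the Smirnov class after multiplication by $e^{iaw}$ with $a$ large. Hence $y_+$ is an outer function times an exponential. By \eqref{y} and \eqref{ends}, $y_+(t,i\kappa)>0$ and $\kappa^{-1}\log y_+(t,i\kappa)\to-\tau$, which identifies the exponential. Formula \eqref{flux} holds because $T_t(k)$ is real and unimodular. $\blacksquare$

\section{Scattering}

We need two known facts.
\begin{itemize}
\item The functional $\int\log\im m(k+i0)\,dP$ is upper semicontinuous under locally uniform convergence of Herglotz functions, \cite{KiS}.
\item Let $\mu$ be a finite complex measure and $\nu$ a finite positive measure. At almost every point with respect to the singular part of $\nu$, the ratio of the Cauchy transforms of $\mu$ and $\nu$ tends nontangentially to $d\mu/d\nu$, \cite{Pol}.
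\end{itemize}
The proof of Theorem \ref{t3} rests on two lemmas. In both, the hypotheses of the theorem are assumed.

\begin{lem}\label{relax}
As $t\to+\infty$ we have $c(t)\to c_0$. Moreover $m_+(t,k)\to i\sqrt{c_0}$ in $P$-measure, and $\log\im m_+(t,k)\to\log\sqrt{c_0}$ in $L^1(P)$.
\end{lem}

{\it Proof.} For a symmetric matrix $M$,
$$
\re\det M+2\det\im M=\re(M_{11}\overline{M_{22}})-|M_{12}|^2 .
$$
Substituting \eqref{Mm}, we find
$$
\T=\frac{4\im m_+\,|\im m_-|}{|m_+-m_-|^2}.
$$
The logarithm of the modulus of a Herglotz function is $P$-integrable. So the hypothesis on $\T$ implies $\log\im m_+(0,\cdot)\in L^1(P)$. Write $m_+(t,i)=in(t)$ and
$$
K(t)=\log n(t)-\int\log\im m_+(t,k)\,dP .
$$
This is finite by \eqref{flux} and nonnegative by Jensen's inequality.

Fix $t>0$, and define $\hat m,\hat y$ by $T_t(w)(1,\hat m)=\hat y\,(1,in(t))$. Then $\hat m$ is a Herglotz function, and $\hat y=y_+$ at $w=i$. We have $1/\hat y=T_{22}-in(t)T_{12}$, and both $T_{22}$ and $-iT_{12}$ are positive on the imaginary axis. Hence $\hat y/y_+$ is bounded above and below there, and the proof of Lemma \ref{outer} applies to $\hat y$. Take logarithms in \eqref{flux} and in its analog for $\hat y$, and integrate. This gives
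$$
\int\log\im\hat m\,dP=\int\log\im m_+(0,k)\,dP+K(t).
$$
As $t\to\infty$, the function $\hat m$ tends to $m_+(0,\cdot)$, since both lie in the same shrinking Weyl discs. By semicontinuity $K(t)\to0$.

Put $\Theta=(m_+-in)/(m_++in)$. Then $\Theta(i)=0$ and
$$
\frac{\im m_+}{n}=\frac{1-|\Theta|^2}{|1-\Theta|^2},\qquad\quad\int\log|1-\Theta|\,dP=0 .
$$
So $K=-\int\log(1-|\Theta|^2)\,dP$, and $\Theta\to0$ in $L^2(P)$. The function $\log|1-\Theta|$ has mean zero and is at most $|\Theta|$, so it tends to zero in $L^1(P)$. Therefore $\log(\im m_+/n)\to0$ in $L^1(P)$, and $m_+/n\to i$ both in measure and locally uniformly in $\C_+$. The two uniform limits \eqref{ends} now give $n(t)\to\sqrt{c_0}$ and $1/q(t)\to\sqrt{c_0}$. $\blacksquare$

\begin{lem}\label{ac}
The measure $\nu$ is absolutely continuous on $\R\setminus\{0\}$.
\end{lem}

{\it Proof.} The measure $\widehat\Sigma$ is absolutely continuous off the origin. So $M/f\to0$ at almost every $k\ne0$ with respect to the singular part of $\nu$. But $\det(M/f)=1$. $\blacksquare$

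{\it Proof of Theorem \ref{t3}.} The substitution $p\to-p$ preserves $f$ and $\T$, so it suffices to let $t\to+\infty$. Write $m=m_+(0,\cdot)$. Let $O$ be the outer function with $|O|^2=\im m/\sqrt{c_0}$ and $O(i)>0$. By Lemmas \ref{outer} and \ref{relax}, $\log|y_+|\to\log|O|$ in $L^1(P)$. By Kolmogorov's inequality for conjugate functions, $e^{-i\tau k}y_+\to O$ in measure.

Since $\im m>0$ almost everywhere, there is a real unimodular matrix $\Omega(k)$ which maps $(1,m)$ to $O\cdot(1,i\sqrt{c_0})$. The vector $(1,i\sqrt{c_0})$ is an eigenvector of $R(\theta)$ with eigenvalue $e^{i\theta}$. Consequently
\begin{equation}\label{meas}
R(-\tau k)\,T_t(k)\longrightarrow\Omega(k)\qquad\text{in $P$-measure},
\end{equation}
and hence also in measure with respect to $\tr\Sigma_0$.

Put $(x_+,p_+)=\Omega(\Lambda)(x,p)(0)$. We use the norm $\sqrt{c_0}|x|^2+|p|^2/\sqrt{c_0}$, which $R$ preserves. The matrix $\Omega$ pulls this form back to $|p-mx|^2/\im m$. By \eqref{Mm},
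$$
M_{22}-2M_{12}\re m+|m|^2M_{11}=2f\im m .
$$
For $k>0$ we have $\im M=\frac\pi2\,d\Sigma/dk$. So the squared norm of $(x_+,p_+)$ has spectral density $\frac4\pi\im f$, which is \eqref{spec}. By \eqref{nu}, Lemma \ref{ac} and the symmetry of $\nu$, this squared norm equals $2(1-\sqrt{c_0})$.

By Lemma \ref{relax}, $|x|^2\to c_0^{-1/2}-1$ and $|p|^2\to\sqrt{c_0}-c_0$. So the squared norm of $(x,p)(t)$ also tends to $2(1-\sqrt{c_0})$. Convergence in measure together with convergence of norms is strong convergence.

It remains to consider nonzero compactly supported data in $\R^d$. The entries of $d\Sigma/dk$ are powers of $k$ times spherical means of products of Fourier transforms. So $S=\im M$, restricted to $k>0$, extends to an entire function of exponential type with polynomial growth on $\R$. Such a function is of bounded type in $\C_+$. Therefore, on $k>0$, the two functions
$$
\det S\qquad\text{and}\qquad \im f^2=\tr\bigl(\operatorname{adj}S\cdot(M-iS)\bigr)
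$$
are boundary values of functions of bounded type. Each of them either vanishes identically or has a $P$-integrable logarithm.

Near $k=0$ the matrix $\re M=-\diag(1,c_0)/k+O(|\log k|)$ is negative definite, and $S\ne0$ apart from isolated points. So $\im f^2$ does not vanish identically. Since $\T$ is even and $\T\ge(\im f^2)^2/4|f|^4$, we get $\log\T\in L^1(P)$. $\blacksquare$

\begin{exa}\label{osc}
In $\R^d$ take $u_t(0)=0$, and a Schwartz function $u(0)$ with Fourier support in $1\le|\xi|\le2$ and $\|\nabla u(0)\|^2>3$. Then $E<1$, and $D=c_0\alpha_0$ is negative just to the left of $w=1$. Suppose that $q(t)\to q_*$ as $t\to+\infty$. Then the Weyl functions $m_\pm(t,\cdot)$ tend to $\pm i/q_*$, and $M_{11}\to q_*f$ by \eqref{Mm}. The measures $\widehat\Sigma_t$ vanish on $(0,1)$, so $\nu$ does too. Then $D=w^2f^2\ge0$ on $(0,1)$, a contradiction. Thus the wave speed has no limit.
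\end{exa}

\section{Bands and gaps}

In this section and the next, $\Lambda$ and the data are as in Theorem \ref{t2}, and every excited eigenvalue is a pole of $D$. Let $\B$ be the closure of $\{k\in\R:D(k)>0\}$. Its components are the {\it bands}, and the components of its complement in $\R$ are the {\it gaps}. The origin is an interior point of $\B$.

Between the poles of $M$ we have $M'>0$. So $D$ has at most two zeros between consecutive poles, and $\alpha$ has at most one zero, which is simple. A zero of $D$ is either simple, and then it is the end of a gap, or double, and then $M=0$ there and $D>0$ nearby. In the same way a pole of $D$ is either simple, and then it is the end of a gap, or double and interior to $\B$. The residue of $M$ has rank one or two accordingly. In particular $W$ is regular and $D<0$ in the gaps.

Put $I_j=\{2^j\le|k|<2^{j+1}\}$, and let $e_j$ be the mass of $\tr\Sigma$ on $[2^{j-1},2^{j+2}]$. We call a set $X\subset\R$ {\it thin} if $\int_Xdk/(1+|k|)<\infty$.

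\begin{lem}\label{boole}
For large $j$ we have $D\ge1/2$ and $|\alpha|\le2q$ on $I_j$, outside a set of measure $O(2^je_j)$. In particular these inequalities hold off a thin set. This uses only the finiteness of the energy.
\end{lem}

{\it Proof.} The entries of $W-\diag(q,1/q)$ are integrals of $k^2/(w^2-k^2)$ or $wk/(w^2-k^2)$ against the entries of $\Sigma$. For $w\in I_j$, the part of $\Sigma$ outside $[2^{j-1},2^{j+2}]$ contributes $o(1)$, by dominated convergence. The remaining part is the Cauchy transform of a measure of variation $O(2^je_j)$. By Boole's formula it exceeds $\delta$ only on a set of measure $O(2^je_j/\delta)$. $\blacksquare$

Below we use several times that the mean of the Poisson kernel with pole $s\in\R$, over a disc of radius $r$ centered at $k\in\R$, is at most $Cr/(r^2+(k-s)^2)$.

\begin{lem}\label{PL}
Let $v\ge0$ be subharmonic in $\C$, with $\int v\,dP<\infty$. Suppose that in both half--planes $v$ is dominated by the Poisson integral of its values on $\R$. If $v$ is bounded on $\R$ off a thin set $X$, then $v$ is constant.
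\end{lem}

{\it Proof.} Let $V(r)=\max_{|w|\le r}v$ for $r\ge1$. The mean value inequality gives
$$
V(r)\le C\int\frac{r\,v(k)\,dk}{r^2+k^2}.
$$
Hence $U=\sup V(r)/(1+\delta r)$ is finite for every $\delta>0$. Splitting the integral, we get for any $r_0\ge1$
$$
V(r)\le C(r_0)+CU(1+\delta r)\int_{X,\ |k|>r_0}\frac{dk}{|k|}.
$$
For large $r_0$ this yields $U\le2C(r_0)$, uniformly in $\delta$. So $v$ is bounded, and a bounded subharmonic function in $\C$ is constant. $\blacksquare$

Let $g(w,w')$ be the Green function of $\C\setminus\B$, extended by zero to $\B$.

\begin{lem}\label{widom}
The sum over all gaps of the maximum of $g(\cdot,i)$ in the gap is finite.
\end{lem}

{\it Proof.} Put $L_j=2^j\bigl(2^{-dj}+\sum_{l\ge0}e_l2^{-d|l-j|}\bigr)$. Then $L_{j\pm1}\asymp L_j$, and the gaps occupy length $O(L_j)$ in $I_j$. By the hypothesis on the data, $\sum2^{j(d-2)}L_j<\infty$. In particular $\sum L_j2^{-j}<\infty$. Only $O(2^{jd})$ gaps meet $I_j$. So it suffices to show that
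$$
g_j:=\max_{I_j}g(\cdot,i)\le CL_j4^{-j}.
$$
By monotone convergence we may close all gaps beyond some point, provided that $C$ does not depend on this point. Then $U=\sup g_j4^j/L_j$ and $I=\int_\R g(k,i)\,dk$ are finite.

In each half--plane, $g(\cdot,i)$ is the Poisson integral of its real values. In $\C_+$ one must add the Green function of $\C_+$, which is $O(\im w/|w|^2)$ at infinity. Apply the mean value inequality in a disc of radius $r=AL_j\le2^{j-2}$ centered at a point of $I_j$. We obtain
$$
g_j\le C\,\frac{r(1+I)}{4^j}+\frac Cr\sum_{|l-j|\le1}g_lL_l\le C\,\frac{L_j}{4^j}\Bigl(A(1+I)+\frac UA\Bigr).
$$
On $\R$, the function $g(\cdot,i)$ is bounded by a constant which depends only on the band containing the origin. Therefore
$$
I\le C(j_0)+CU\sum_{j\ge j_0}L_j^24^{-j}.
$$
Choose $A$ large and then $j_0$ large. We get $U\le C+U/2$, as required. $\blacksquare$

\section{Abel's theorem. Almost periodicity}

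Let $\varphi_t$ be the flow of Theorem \ref{t1}, and let $\K$ be the closure of our orbit. Each mode moves in a fixed space of dimension at most two, and the high frequencies are uniformly small by \eqref{tail}. So $\K$ is compact. All its points have the same $E$, the same $D$ and the same excited eigenvalues.

Let $\xi\in\K$, and let $\mu$ be a zero of $\alpha_\xi$ in a gap. Since $\beta(\mu)^2=-D(\mu)\ne0$, the point $\mu$ is a pole of exactly one of the functions $m_\pm$. Let $\varepsilon(\mu)=\pm1$ accordingly, and put
$$
G_\xi(w)=\sum_\mu\varepsilon(\mu)\,g(w,\mu).
$$
In each half--plane, $g(\cdot,\mu)$ is the Poisson integral of its real values. By the mean value inequality, $g(w,\mu)\le Cg(i,\mu)$ for $w$ in a compact set and $\mu$ large. So by Lemma \ref{widom} the series converges locally uniformly, uniformly in $\xi$, and $G_\xi$ is also a Poisson integral.

If $\xi_j\to\xi$, then $G_{\xi_j}\to G_\xi$ locally uniformly away from the zeros of $\alpha_\xi$ and the ends of the gaps. Indeed, a zero inside a gap varies continuously together with its sign, and $g(w,\mu)\to0$ when $\mu$ tends to an end.

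We now compare two orbits. Primes refer to the second one.

\begin{lem}\label{abel}
Let $\xi,\xi'\in\K$, and let the times $t,t'$ correspond to the same value of $\tau$. Put $\eta=\varphi_t\xi$, $\eta'=\varphi_{t'}\xi'$ and $r_\pm=y_\pm(t,\cdot)/y'_\pm(t',\cdot)$. Then
$$
r_+r_-=\frac{\alpha_\eta\alpha_{\xi'}}{\alpha_\xi\alpha_{\eta'}},\qquad\quad
\log\Bigl|\frac{r_+}{r_-}\Bigr|=G_\xi-G_\eta-G_{\xi'}+G_{\eta'} .
$$
\end{lem}

{\it Proof.} The first formula follows from \eqref{y}. The functions $y_\pm$ are real in the gaps and continue through them meromorphically. Since $T_t$ is invertible, $y_\pm$ gains a zero at each pole of $m_\pm(t,\cdot)$ and a pole at each pole of $m_\pm(0,\cdot)$, and has no others. On the bands $y_-=\overline{y_+}$. Near each point of $\B$ the quotient $y_+/y_-$ is meromorphic in a local parameter and has modulus one on the band, so it is regular and nonzero there.

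Hence the difference $h$ of the two sides of the second formula is harmonic off $\B$, continuous in $\C$, and zero on $\B$. By Lemma \ref{outer} the exponential factors in $r_\pm$ cancel, so $r_\pm$ are outer. Thus $h$ is the Poisson integral of its real values. The gaps form a thin set, and Lemma \ref{PL} applied to $|h|$ gives $h=0$. $\blacksquare$

\begin{lem}\label{equi}
Let $\xi_j$ and $\xi_j'$ tend to the same point $\xi\in\K$, and let $t_j,t_j'$ correspond to equal values of $\tau$. Suppose that $\eta_j=\varphi_{t_j}\xi_j\to\eta$ and $\eta_j'=\varphi_{t_j'}\xi_j'\to\eta'$. Then $\eta=\eta'$ and $t_j-t_j'\to0$.
\end{lem}

{\it Proof. The spectral matrices coincide.} Let $Z\subset\R$ be the discrete set of zeros and poles of $D,\alpha_\xi,\alpha_\eta,\alpha_{\eta'}$. It does not contain $0$. The functions $r_{\pm,j}$ of Lemma \ref{abel} are positive on the imaginary axis, and their moduli converge. They are real in the gaps and conjugate to each other on the bands. By reflection they converge locally uniformly in a neighborhood of $\overline{\C_+}\setminus Z$. The limits $r_\pm$ are outer, equal $1$ at the origin, and satisfy
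$$
r_+r_-=\alpha_\eta/\alpha_{\eta'},\qquad\quad\log|r_+/r_-|=G_{\eta'}-G_\eta .
$$

The function $F=(r_+-r_-)\,\alpha_{\eta'}/(i\sqrt D)$ is real on $\R\setminus Z$, so it extends to $\C\setminus Z$. It satisfies
$$
|F|\le2\,|\alpha_\eta\alpha_{\eta'}/D|^{1/2}\,e^{|G_\eta-G_{\eta'}|/2}.
$$
The right side is bounded near points of $Z$ in the gaps. Near a point $a\in Z\cap\B$ it is $O(|w-a|^{-1/2})$, by the description of the zeros and poles of $D$ in Section 6. So $F$ is entire. It belongs to the Smirnov class in both half--planes, and by Lemma \ref{boole} it is bounded on $\R$ off a thin set. Lemma \ref{PL}, applied to $\log^+|F|$, shows that $F$ is constant. Hence $F=F(0)=0$.

Thus $r_+=r_-$ is real on $\R\setminus Z$, and it is a single valued square root of $\alpha_\eta/\alpha_{\eta'}$. At a regular point of $W$, the function $\alpha$ has order $0$ or $1$. At a pole of $W$ it has order $-1$ or $0$, since otherwise $D$ would be regular there. So the quotient $\alpha_\eta/\alpha_{\eta'}$, having only even orders, has neither zeros nor poles. It is outer in both half--planes, hence constant. We conclude that $r_\pm=1$ and $\alpha_\eta=\alpha_{\eta'}$.

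The same argument applies after adding any constant to $\tau$. So $\alpha$, and with it $q=\alpha(i\infty)$, agree along the orbits of $\eta$ and $\eta'$. The equations $\dot\alpha=2w\beta$ and $\dot\beta=w(\gamma-c\alpha)$ now give $W_\eta=W_{\eta'}$.

{\it The times.} By \eqref{y}, the derivative of $r_{+,j}$ at $w=0$ is $i\sqrt{c_0}\,(t_j-t_j')$. Since $r_{+,j}\to1$ near the origin, $t_j-t_j'\to0$.

{\it The modes.} Fix an excited eigenvalue $k$. The matrix $A_\xi=(w-k)W_\xi J$ is traceless, holomorphic near $k$, and nonzero at $k$. Its determinant does not depend on $\xi$. Its eigenvectors are $(1,m_\pm)$, and the flow conjugates it by $T$.

Choose a real cyclic vector $v$ of $A_\xi(k)$, and put
$$
C_j=[v,A_{\xi_j}v]\,[v,A_{\xi_j'}v]^{-1}.
$$
Near $k$ this matrix is holomorphic, tends to $I$, and satisfies $C_jA_{\xi_j'}=A_{\xi_j}C_j$. Let $T_j,T_j'$ be the transfer matrices of the two orbits. Then $Q_j=T_jC_j(T_j')^{-1}$ is holomorphic near $k$ and real on $\R$. On a small upper semicircle around $k$ with ends outside $Z$, it maps $(1,m_\pm(\eta_j'))$ to $(1+o(1))\,r_{\pm,j}\,(1,m_\pm(\eta_j))$. So $Q_j\to I$ on the whole circle, and therefore at $k$.

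Restrict all vectors to the eigenspace of $k$. Then
$$
\eta_j-Q_j(k)\eta_j'=T_j(k)\bigl(\xi_j-C_j(k)\xi_j'\bigr).
$$
The vector in parentheses tends to zero, and it lies in $\operatorname{ran}\Sigma_{\xi_j}(\{k\})\otimes H$. The matrices $T_j(k)$ are bounded on these ranges. Indeed, $T_j\Sigma_{\xi_j}(\{k\})T_j^\top$ is bounded, and the rank of $\Sigma(\{k\})$ is constant on the compact set $\K$. So $\eta$ and $\eta'$ have the same component in each eigenspace. $\blacksquare$

{\it Proof of Theorem \ref{t2}.} Suppose that all excited eigenvalues are poles of $D$. Let $\xi_j,\xi_j'\in\K$ have a common limit, let $t_j$ be arbitrary, and choose $t_j'$ as in Lemma \ref{equi}. By that lemma and compactness, $\varphi_{t_j}\xi_j-\varphi_{t_j'}\xi_j'\to0$ and $t_j-t_j'\to0$. Hence $\varphi_{t_j}\xi_j-\varphi_{t_j}\xi_j'\to0$. So the maps $\varphi_t$ are equicontinuous on $\K$. The translates of our solution then form a precompact family in the uniform norm, and the solution is almost periodic by Bochner's criterion.

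Conversely, suppose that an excited eigenvalue $k$ is not a pole of $D$. Then the residue of $M$ has rank one:
$$
M(w)=\frac{vv^\top}{k-w}+M_0+O(w-k),\qquad\quad \dot v=kNv .
$$
The matrix $M_0$ is bounded in $t$, because the eigenvalue is isolated. The residue of $\det M$ is a multiple of $(Jv)^\top M_0Jv$. Its vanishing means that $M_0Jv=\lambda v$ with $\lambda(t)$ real and bounded. Lemma \ref{lax} gives
$$
\dot M_0=k(NM_0+M_0N^\top)-Nvv^\top-vv^\top N^\top ,
$$
whence $\dot\lambda=v^\top JNv=cv_1^2+v_2^2$. So $v$ is square integrable on $\R$. It is also Lipschitz, and therefore it tends to zero as $t\to\pm\infty$. A nonzero function with this property is not almost periodic. $\blacksquare$

\end{document}
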